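# Minimal flows and minimal diffeomorphisms of Euclidean space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ we construct a bounded real-analytic vector field on $\mathbb R^n$ all of whose orbits are dense. Each time-$t$ map with $t\neq0$ is a minimal diffeomorphism. A variant has one fixed point and all other orbits dense. This answers Ulam's Problem 115 of the Scottish Book in every dimension $n\ge 3$.

## 1. Introduction

A homeomorphism or flow is *minimal* if every orbit is dense. Orbits are two-sided, since by Gottschalk [G] a homeomorphism of a noncompact locally compact space cannot have all forward orbits dense.

In Problem 115 of the Scottish Book [M], Ulam asked whether $\mathbb R^n$ has a homeomorphism with a dense orbit, and whether all points but one can have dense orbits. The second question, and the companion question of whether $\mathbb R^n$ has a minimal homeomorphism, have the following history.

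* Homeomorphisms with *some* dense orbit go back to Besicovitch [B] and Oxtoby [O].
* The plane has no minimal homeomorphism (see Brechner–Mauldin [BM]). After work of Handel [H], Le Calvez and Yoccoz [LY] proved the same for every finitely punctured 2-sphere. So the answer to Ulam's second question is negative for $n=2$.
* Hernández-Corbato, Le Calvez and Ruiz del Portal [HLR] proved that $\mathbb R^3$ has no *orientation-reversing* minimal homeomorphism.
* Minimal diffeomorphisms exist on odd-dimensional spheres [FH]. Minimal flows exist on noncompact orientable surfaces of positive genus (Benière) and on many nonorientable ones; see [EPS].

To my knowledge, no minimal homeomorphism or minimal continuous flow was known on $\mathbb R^n$ or $\mathbb R^n\setminus\{0\}$ for any $n\ge3$.

**Theorem 1.** *For every $n\ge3$ there is a bounded vector field on $\mathbb R^n$, with entire components, whose flow is minimal. For every $t\ne0$, its time-$t$ map is a minimal real-analytic diffeomorphism.*

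Thus, for $n\geq 1$, the space $\mathbb R^n$ has a minimal homeomorphism if and only if $n\ge3$.

**Theorem 2.** *For every $n\ge3$ there is a real-analytic diffeomorphism of $\mathbb R^n$ that fixes one point and has all other orbits dense. There is a $C^\infty$ diffeomorphism of $S^n$ with the same property. Both are time-one maps of flows.*

We make no claim about invariant volumes, or about Gottschalk's question on minimal flows on the closed manifold $S^3$.

**Method.** The starting idea is Adams's dynamical surgery [A]. He builds an analytic flow by meeting countably many requirements one at a time. Each is met by cutting and regluing along transversals outside the region already constructed, so the limit costs no regularity. The price is a manifold with infinitely generated fundamental group.

We must keep the manifold equal to $\mathbb R^n$ and control every orbit. We therefore perform all surgeries inside one $C^1$ model flow on a manifold $N\cong\mathbb R^n$, built in Sections 2 and 3. Any compact piece of the model can be re-embedded so that a prescribed open subset meets every orbit (Sections 4 and 5). A stability lemma then lets us iterate with analytic fields (Sections 6 and 7). Using Denjoy sets in place of periodic orbits is an idea of Schweitzer [Sc]. The iteration is in the spirit of Anosov–Katok [AK].

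"Smooth" means $C^\infty$. Convergence in $C^1$ means convergence on compact sets.

## 2. A Denjoy flow with an Anosov symmetry

Let $\mathbb T=\mathbb R^2/\mathbb Z^2$ and $A=\begin{pmatrix}2&1\\1&1\end{pmatrix}$. In orthonormal eigencoordinates, $A(u,s)=(\lambda u,s/\lambda)$ with $\lambda>1$.

We use Smale's derived-from-Anosov construction [Sm]. Take smooth functions $\eta,\zeta$ with small supports, such that $0\le\eta\le1$, $\zeta'\le1$, and $\eta=1$, $\zeta(s)=s$ near $0$. Let $f$ be $A$ followed by the time-one map of $\frac32(\log\lambda)\eta(u)\zeta(s)\partial_s$. Then
$$Df=\begin{pmatrix}\lambda&0\\a_1&a_2\end{pmatrix},\qquad 0<a_2\le\lambda^{1/2},$$
and $f(u,s)=(\lambda u,\lambda^{1/2}s)$ on a small round disc $D_0$ about $0$.

A field $W=\partial_u+\sigma\partial_s$ satisfies $Df\cdot W=\lambda\,W\circ f$ exactly when
$$\sigma=(a_1/\lambda)\circ f^{-1}+\mathcal L\sigma,\qquad \mathcal L\sigma=(a_2\sigma/\lambda)\circ f^{-1}.$$
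In supremum norms, for some constant $C$,
$$\|\mathcal L\sigma\|\le\lambda^{-1/2}\|\sigma\|,\qquad \|\partial_s\mathcal L\sigma\|\le\lambda^{-1}\|\partial_s\sigma\|+C\|\sigma\|,$$
$$\|\partial_u\mathcal L\sigma\|\le\lambda^{-3/2}\|\partial_u\sigma\|+C(\|\partial_s\sigma\|+\|\sigma\|).$$
So $\mathcal L$ contracts the norm $\|\sigma\|+\epsilon\|\partial_s\sigma\|+\epsilon^2\|\partial_u\sigma\|$ for small $\epsilon$, and there is a $C^1$ solution $\sigma$. Since $f^{-1}D_0\subset D_0$ and $a_1=0$ on $D_0$, we have $\sigma=0$ on $D_0$.

Let $\psi_t$ be the flow of $W$. It maps $s$-lines to $s$-lines, and $f\psi_t=\psi_{\lambda t}f$.

There is no periodic orbit, since its images under $f^{-j}$ would have periods tending to zero. By Poincaré's theory of flows on the torus, $\psi$ has a unique minimal set $\Lambda$, which is the $\alpha$- and $\omega$-limit set of every point. In particular $f(\Lambda)=\Lambda$.

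If $\psi_t(0)=(u,s)\in D_0$, then applying $f^{-j}$ for large $j$ gives $u=t$. Hence $0$ is not recurrent, and $0\notin\Lambda$. By minimality $\Lambda=\partial\Lambda$, so $\Lambda$ is nowhere dense.

**Gaps.** Every $s$-half-line is dense and transverse to $W$, so it meets $\Lambda$. Thus each point outside $\Lambda$ lies in a compact $s$-segment $J$ that meets $\Lambda$ exactly in its endpoints. The map $(x,p)\mapsto\psi_x(p)$ is injective on $\mathbb R\times\operatorname{int}J$, since otherwise the endpoints would be periodic. Call its image a *gap*.

The length of $\psi_xJ$ is integrable in $x$, because the gap has finite area. Its logarithm is Lipschitz. So the length tends to $0$ as $|x|\to\infty$, and we obtain:

**(G)** *Every neighbourhood of every point of $\Lambda$ contains $\psi_xJ$ for arbitrarily large positive $x$, and for arbitrarily large negative $x$.*

Call a compact subset of $\mathbb T$ *tame* if it lies in some $\psi_{[-t,t]}(J')$, where $J'$ is a closed subsegment of such a $J$ containing at most one endpoint of $J$. The coordinate $x$ is continuous on a tame set. The maps $f^{\pm1}$ preserve tameness.

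Let $G$ be the gap containing $0$. The $C^1$ coordinates $(x,y)\mapsto\psi_x(0,y)$ identify $G$ with a strip $\mathbb R\times(y_{\min},y_{\max})$ on which $W=\partial_x$. They equal $(u,s)$ on a closed round disc $D\subset D_0\cap G$ of radius $\rho_0$ about $0$. Let $(\rho,\omega)$ be polar coordinates on the strip, and put
$$R_+=\{y=0,\ x<0\},\qquad R_-=\{y=0,\ x>0\}.$$
Both rays are $f$-invariant and accumulate on all of $\Lambda$.

Cut off the field $-(\log\lambda)(u\partial_u+\frac12s\partial_s)$ inside $D$, leaving it unchanged near $0$. Let $f_0$ be $f$ followed by its time-one map. Then $f_0$ is the identity near $0$ and preserves $R_\pm$, and $f_0^{\pm1}$ preserve tameness.

**Lemma 2.1.** *The open book with page the one-holed torus and monodromy $f_0$ is $S^3$.*

*Proof.* Consider a diffeomorphism of $(\mathbb T,0)$ together with a path in $GL_2^+(\mathbb R)$ between its derivative at $0$ and the identity. Straightening near $0$ along the path gives a mapping class of the one-holed torus. This depends only on the homotopy class of the path and respects composition.

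The two elementary shears, with the paths $\begin{pmatrix}1&t\\0&1\end{pmatrix}$ and $\begin{pmatrix}1&0\\t&1\end{pmatrix}$, give Dehn twists of opposite signs along curves meeting once. Their product is $A$ with the path $\begin{pmatrix}1+t^2&t\\t&1\end{pmatrix}$.

Along our isotopy from $A$ to $f_0$, the derivative at $0$ is positive and diagonal in $(u,s)$. Both paths therefore lie in the convex set of positive definite symmetric matrices. So $f_0$ represents the product of the two twists. The open book is thus a double Hopf stabilization of the trivial open book of $S^3$, namely the figure-eight fibration. ∎

## 3. The model

### Two fields on the punctured torus

Fix $0<\rho_1<\rho_0$. Take a smooth nonincreasing function $\chi(\rho)$, equal to $1$ near $0$ and supported in $[0,\rho_0)$, with $\chi(\rho_1)=\frac12$ and $\chi'(\rho_1)<0$. On $\mathbb T\setminus\{0\}$ set
$$W_\pm=\pm(1-\chi)W+\chi\,\partial_\rho .$$
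In $G$, the field $W_+$ is given by $\dot x=1-\chi+\chi\cos\omega$ and $\dot y=\chi y/\rho$. It has the following properties. So does $W_-$, with $x$ replaced by $-x$ and $R_+$ by $R_-$.

**(W1)** The only zero is $(-\rho_1,0)$. It is a hyperbolic saddle with stable manifold $R_+$. The sign of $y$ is invariant, and one unstable separatrix lies in each of $\{y>0\}$ and $\{y<0\}$.

**(W2)** Every forward orbit outside $R_+$ eventually follows $W$, and in $G$ it has $x\to+\infty$. This is clear on $R_-$ and outside $G$. For $y\ne0$, the function $x+2\rho_0\log|y|$ has derivative at least $1$, and $y$ is bounded.

**(W3)** On $\{x\le-\rho_1\}$ minus the saddle, $\dot x\ge1-2\chi(\rho)>0$. So orbits cross $\{x=-\rho_1\}$ at most once, and backward orbits starting in this region have $x\to-\infty$.

### The manifold $M$

Let $H$ be $(\mathbb T\setminus\{0\})\times[-\frac\pi2,\frac\pi2]$, with points $(p,\theta)$, completed by a *binding* circle $\{\rho=0\}$. Near the binding, the smooth coordinates are $w=\rho e^{i\theta}$ and $\omega$, with $\operatorname{Re}w\ge0$. Thus $H$ is half of an open book. Its boundary $F$ consists of the binding and two *sheets* $\{\theta=\pm\frac\pi2\}$, each a copy of $\mathbb T\setminus\{0\}$.

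Put $m=n-3$. When $m=0$, the variable $v\in\mathbb R^m$ below can be ignored. Choose smooth functions as follows.

* $r:\mathbb T\setminus\{0\}\to(0,1]$ equals $\rho$ near $0$.
* $c_0(\theta)\ge0$ is positive exactly for $|\theta|<1$, and $c_0(0)=1$.
* $a:H\to[0,1]$ vanishes near $F$. It equals $1$ where $|\theta|\le1$ and $p$ is outside the disc $\{\rho<\rho_1/2\}$.

On $H\times\mathbb R^m$ define
$$X_\pm=\bigl(\chi\cos\theta+(1-\chi)c_0(\theta)\bigr)W_\pm-\frac{\sin\theta}{r}\,\partial_\theta-a\,v\cdot\partial_v .$$
Near the binding these fields equal $\partial/\partial(\operatorname{Re}w)$. They are $C^1$ everywhere. Near the boundary they are smooth and preserve $v$, and they point strictly inward along it.

Along every forward orbit, $\theta\to0$ and $v\to0$, while $p$ follows a $W_\pm$-orbit at a rate tending to $1$. Every backward orbit with $\theta\ne0$ reaches the boundary.

Take a smooth $k:[0,\infty)\to[0,1]$, supported in $[0,\rho_0^2)$, with $k^{-1}(1)=\{0\}$. Define a diffeomorphism $\gamma_v$ of $F$ in two steps. First apply $f_0$ on the lower sheet and the identity elsewhere. Then, on both sheets and the binding, apply
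$$(\rho,\omega)\mapsto\bigl(\rho,\ \omega+\pi k(\rho^2+|v|^2)\bigr).$$

Let $M_\pm$ be two copies of $H\times\mathbb R^m$. Glue $(z,v)\in\partial M_-$ to $(\gamma_vz,v)\in\partial M_+$, using the flows to define collars. We obtain a smooth manifold $M$ with a complete $C^1$ vector field
$$X=X_+\ \text{ on }M_+,\qquad X=-X_-\ \text{ on }M_-.$$
Write $\varphi_t$ for its flow. The common boundary $\mathcal F$ is a smooth transversal that each orbit meets at most once. On $\mathcal F$ we use the coordinates of $\partial M_+$.

The field $X$ has two zeros $q_\pm\in M_\pm$, given by the saddles at $\theta=0$, $v=0$. The zero $q_+$ is hyperbolic, with one-dimensional unstable manifold. Let $\Lambda_\pm\subset M_\pm$ be the copies of $\Lambda$ at $\theta=0$, $v=0$.

The points of $\mathcal F$ that converge forward to $q_+$, and those that converge backward to $q_-$, form the sets
$$\mathcal B_+=\{\omega=\pi\},\qquad \mathcal B_-=\{\omega=\pi k(\rho^2+|v|^2)\}.$$
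These formulas refer to the binding and to the copies of $G$ in both sheets. The two sets meet in exactly one point,
$$b=(\rho=0,\ \omega=\pi,\ v=0).$$
By (W2), a point of $\mathcal F\setminus\mathcal B_+$ has $\omega$-limit set $\Lambda_+$, and a point of $\mathcal F\setminus\mathcal B_-$ has $\alpha$-limit set $\Lambda_-$.

### The manifold $N$

We remove from $M$ the closed set $Z=\Gamma\cup h\cup I_+\cup I_-$, where:

* $\Gamma=\{\rho=0,\ \omega=\pi+|v|^2/(1+|v|^2)\}\subset\mathcal F$. It meets $\mathcal B_+\cup\mathcal B_-$ only at $b$.
* $h$ is the orbit of $b$ together with its endpoints $q_\pm$.
* $I_\pm\subset M_\pm$ is the $s$-segment $\{x=\mp\rho_1,\ 0\le y\le y_{\max}\}$ at $\theta=0$, $v=0$. It joins $q_\pm$ to a point $\ell_\pm\in\Lambda_\pm$.

Put $N=M\setminus Z$.

**Lemma 3.1.** *$N$ is diffeomorphic to $\mathbb R^n$.*

*Proof.* The map $v:M\to\mathbb R^m$ is a proper submersion. The rotation in $\gamma_0$ is isotopic to the identity, so the fibre over $0$ is $S^3$ by Lemma 2.1. Hence $M\cong S^3\times\mathbb R^m$. The set $\Gamma$ is a smooth section, which can be made constant using the group structure of $S^3$. So $M\setminus\Gamma\cong\mathbb R^n$.

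Removing a properly and smoothly embedded ray $[0,\infty)$ does not change the diffeomorphism type: one pushes it to infinity inside a tubular neighbourhood. Apply this to the two halves of $h\setminus\{b\}$, and then to the two sets $I_\pm\setminus\{q_\pm\}$. ∎

From now on, an *orbit* of the model means an orbit of the incomplete field $X|_N$. Call an orbit *exceptional* if it lies in one of the sets
$$\mathcal E_\pm=\{y=0,\ \mp x\ge\rho_1,\ \theta=0,\ v\ne0\}\subset M_\pm .$$
These sets are empty if $n=3$.

**Lemma 3.2.** *The closure in $M$ of each nonexceptional orbit contains $\Lambda_+$ or $\Lambda_-$. No compact subset of $N$ contains a half-orbit.*

*Proof.* Orbits are the pieces into which $Z$ cuts the trajectories of $X$ in $M$.

Consider first a trajectory crossing $\mathcal F$ at $z\ne b$. It misses $h$. It also misses $I_\pm$, because trajectories through $I_\pm$ do not meet $\mathcal F$, by (W3). If $z\notin\Gamma$, the trajectory is uncut, and $z$ lies outside at least one of $\mathcal B_\pm$. If $z\in\Gamma$, then $z$ lies outside both, so the two halves accumulate on $\Lambda_+$ and $\Lambda_-$ respectively.

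Now consider a nonconstant trajectory in the interior of $M_+$; the case of $M_-$ is symmetric. It has $\theta=0$.

* If $p\in R_+$, then $x\le-\rho_1$. Either the trajectory is exceptional, or $v=0$ and it is uncut with $\alpha$-limit set $\Lambda_+$.
* If $p\notin R_+$, its $\omega$-limit set is $\Lambda_+$. It can be cut only by $I_+$, and only once. In that case $v=0$, and the backward half also accumulates on $\Lambda_+$, by (W3).

This proves the first claim. Consequently the closure of every orbit contains one of the points $\ell_\pm,q_\pm$ of $Z$. If a half-orbit stayed in a compact subset of $N$, its limit set would contain an orbit without this property. ∎

**Lemma 3.3.** *Let $C\subset M_+$ be compact and disjoint from the binding. Suppose its projection to $\mathbb T$ is tame and misses $R_+$. For every neighbourhood $O$ of $\ell_+$ there is a continuous $\tau:C\to(0,\infty)$ with $\varphi_{\tau(z)}(z)\in O$ for all $z\in C$. The symmetric statement holds in $M_-$ for negative times.*

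*Proof.* Along each trajectory starting in $C$, the gap coordinate $x$ tends to $+\infty$. For large $x$ we have $\dot x=c_0(\theta)$, and $|\theta|$ is nonincreasing. So each sufficiently high level $\{x=x_*\}$ is crossed once, transversally, at a time depending continuously on the starting point. As $x_*\to\infty$, the values of $\theta$ and $v$ at the crossing tend to $0$ uniformly. Choose $x_*$ by (G). ∎

## 4. Surgery

A *model field* is a field $\nu X$ on $N$ with $\nu:N\to(0,1]$ smooth. All model fields have the same orbits. An embedding $e$ *carries $Y$ to $Y'$* if $De\cdot Y=Y'\circ e$.

Let $\Sigma\subset N$ be a smooth hypersurface transverse to $X$. A compact set $C\subset\Sigma$ is *movable* if:

1. each orbit meets $C$ at most once;
2. for every compact $K\subset N$ there are continuous functions $\tau_-<0<\tau_+$ on $C$ such that each segment $\varphi_{[\tau_-(z),\tau_+(z)]}(z)$ lies in $N$ and has both endpoints outside $K$.

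The definition is unchanged if $X$ is replaced by another model field.

The next lemma cuts along two transversals outside $K$ and reglues by a map and its inverse.

**Lemma 4.1.** *Let $X'$ be a model field, $K\subset N$ compact, and $C\subset\Sigma$ movable. Let $P\subset K$ be a finite set whose orbits miss $C$. There are a model field $X''$ and an open neighbourhood $\Sigma_1$ of $C$ in $\Sigma$ with the following property.*

*For every compactly supported $C^1$ diffeomorphism $g$ of $\Sigma_1$, there is a $C^1$ embedding $e$ of a neighbourhood of $K$ into $N$, carrying $X'$ to $X''$, such that:*

*(a) if an orbit segment in $K$ joins $z\in C$ to $z'$, then $e(z')$ is on the orbit of $g(z)$;*

*(b) $e$ fixes $P$ pointwise, and fixes every point whose orbit misses $\operatorname{supp}g$.*

*Proof.* Take $\tau_\pm$ for $X'$ and $K$. The flow embeds the set $\{(z,t):\tau_-(z)\le t\le\tau_+(z)\}$ in $N$. For small $\delta>0$, the two end bands of time-width $\delta$ miss $K$ and $C$.

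Fix $T>\max|\tau_\pm|$. Take a smooth $\nu:N\to(0,1]$ that equals $1$ near $K$ and on the part between the bands, and is less than $\delta/(2T)$ on the outer halves of the bands. Let $X''=\nu X'$, with flow $\varphi''$. Then $\varphi''_{\pm T}(C)$ lies in the bands, hence outside $K$.

The map $(z,t)\mapsto\varphi''_t(z)$ is a local diffeomorphism near $C\times[-T,T]$ in $\Sigma\times\mathbb R$, and it is injective on that compact set. So for small $\Sigma_1$ it embeds $\Sigma_1\times[-T,T]$ as a flow box that misses $P$ and whose end faces miss $K$.

Define $e(\varphi''_tz)=\varphi''_t(gz)$ for $z\in\Sigma_1$ and $|t|<T$. Let $e$ be the identity outside $\varphi''_{[-T,T]}(\operatorname{supp}g)$. These definitions agree on their overlap. They give a $C^1$ diffeomorphism of the open set $N\setminus\varphi''_{\{-T,T\}}(\operatorname{supp}g)$, which contains $K$.

This diffeomorphism preserves $X''$, and $X''=X'$ near $K$. Property (b) is immediate. Property (a) holds because a segment in $K$ cannot reach an end face. ∎

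## 5. Making one open set meet every orbit

**Proposition 5.1.** *Let $X'$ be a model field, $K\subset N$ compact, and $U\subset K$ a nonempty open subset of $N$. There is a $C^1$ embedding $e$ of a neighbourhood of $K$ into $N$, carrying $X'$ to a model field, such that $e(U)$ meets every orbit.*

*Proof.* A *move* consists of enlarging $K$, applying Lemma 4.1, and replacing $(K,U,X')$ by $(e(K),e(U),X'')$. It suffices to reach the conclusion in finitely many moves.

Compactly supported diffeomorphisms act transitively on a connected manifold. So Lemma 4.1 gives:

**(∗)** *Let $C$ be connected and movable, and suppose $U$ meets the orbit of some point of $C$. After a move, $U$ meets the orbit of any prescribed point of $C$. Finitely many given points of $U$ whose orbits miss $C$ can be kept in $U$.*

**Step 1: reaching an orbit from $\Lambda_-$ to $\Lambda_+$.** Points with $\theta\ne0$ are dense, and their trajectories lie in $N$ and cross $\mathcal F$ in a sheet. Hence $U$ meets the orbit of a point $(p,v)$ of a sheet, with $p\notin\Lambda$ and $(p,v)\notin\mathcal B_+\cup\mathcal B_-$.

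There is a path in that sheet from $(p,v)$ to a point $(p_0,0)$ with $p_0\in\Lambda$, which misses $\mathcal B_\pm$ and has tame projection. If $p\notin G$, move $v$ to $0$ and then follow an $s$-segment. If $p\in G$, note that the complement of $\mathcal B_+\cup\mathcal B_-$ in $(G\setminus\{0\})\times\mathbb R^m$ consists of the two regions
$$\{\pi k<\omega<\pi\},\qquad\{-\pi<\omega<\pi k\},\qquad\text{where } k=k(\rho^2+|v|^2).$$
Rescaling the angle inside $D$ identifies each region with an open half-strip times $\mathbb R^m$. So we can move within the region to a point with $v=0$ near its boundary leaf, and finish along an $s$-segment.

Let $C\subset\mathcal F$ be the image of the path. Its projection is also tame in the coordinates of $M_-$, where it misses $R_-$. Its trajectories lie in $N$ and meet $\mathcal F$ once. Since $\ell_\pm\in Z$, Lemma 3.3 shows that $C$ is movable.

By (∗), we may assume that $U$ meets the orbit of $(p_0,0)$. It then meets the orbits of all nearby points. Both rays $R_\pm$ accumulate at $p_0$. So $U$ contains points $z_\pm$ whose orbits cross $\mathcal F$ in $\mathcal B_\pm\cap\{v=0\}$, away from the binding.

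**Step 2: reaching $\Lambda_+$.** In the sheet used above, let $\alpha(\rho)$ be the point of $\mathcal B_-$ with radius $\rho$ and $v=0$. The orbit of $z_-$ passes through some $\alpha(\rho_*)$.

Fix $x_1>\max(\rho_*,\rho_0)$. Let $\Sigma\subset M_+\cap N$ be the transversal $\{x=x_1,\ |\theta|<1\}$, with its $s$-segment prolonged slightly beyond $y=y_{\max}$. Let $C$ consist of the points where the following trajectories reach $x=x_1$:

* (i) those starting at $\alpha(\rho)$, for $0<\rho\le\rho_*$;
* (ii) the unstable separatrix of $q_+$ in $\{y>0\}$;
* (iii) those starting on $I_+$ at height $y$, for $0<y\le y_{\max}$.

The crossing points exist by (W2) and depend continuously on $\rho$ and $y$.

As $\rho\to0$, we have $\alpha(\rho)\to b$, so the trajectories (i) follow $h$ arbitrarily close to $q_+$. They have $y>0$ for small $\rho$. By the Hartman–Grobman theorem, they leave a neighbourhood of $q_+$ arbitrarily close to the separatrix (ii). The same holds for (iii) as $y\to0$.

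All these trajectories are distinct. Thus $C$ is an arc that each orbit meets at most once. One endpoint is on the orbit of $z_-$, and the other is in $\Lambda_+$.

We check that $C$ is movable. Its forward trajectories miss $Z$, so Lemma 3.3 supplies $\tau_+$.

To find $\tau_-$, fix a compact $K_1\subset N$. For $z\in C$, let $\Theta(z)$ be the set of $t<0$ such that $\varphi_{[t,0]}(z)\subset N$ and the entire backward orbit of $\varphi_t(z)$ in $N$ misses $K_1$. This set is an interval. We claim that for each $z_0\in C$, a single $t$ belongs to $\Theta(z)$ for all $z\in C$ near $z_0$.

* If $z_0$ has type (i), the backward orbits of nearby points of $C$ converge uniformly to $q_-\in Z$.
* If $z_0$ has type (iii), the backward orbits of nearby points of $C$ end on $I_+\subset Z$ at nearly the same time. Take $t$ slightly later than that time.
* If $z_0$ has type (ii), fix a small linearizing box around $q_+$ that misses $K_1$. Choose $t$ so that the past of $\varphi_t(z_0)$ lies in the interior of the box. For nearby $z\in C$, the past of $\varphi_t(z)$ ends with a segment in the box. This segment either starts on $I_+$, or is preceded by a half-orbit that comes from $q_-$ and stays uniformly close to $h$. In both cases the past misses $K_1$.

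This proves the claim. A partition of unity on $C$ now gives a continuous selection $\tau_-(z)\in\Theta(z)$. So $C$ is movable.

The orbit of $z_+$ converges to $q_+$, so it misses $C$. By (∗), we may assume that $U$ meets $\Lambda_+$ and still contains $z_+$.

**Step 3: reaching $\Lambda_-$.** Apply Step 2 in $M_-$, with time reversed, to the point $z_+$. The situation is symmetric. Near the binding, in the coordinates of $M_-$, the set $\mathcal B_+\cap\{v=0\}$ is $\{\omega=\pi-\pi k(\rho^2)\}$. It approaches $b$ from the side $y>0$, which contains $I_-\setminus\{q_-\}$.

Orbits in $\Lambda_+$ do not enter $M_-$, so we can keep a point of $\Lambda_+$ in $U$. Now $U$ meets both $\Lambda_+$ and $\Lambda_-$. By Lemma 3.2 it meets every nonexceptional orbit. This finishes the proof for $n=3$.

**Step 4: the exceptional orbits.** Let $m\ge1$. Near $\mathcal E_+$ we have $\dot v=-v$. Let $\Sigma$ be the transversal $\{|v|=1\}$ in this region. It meets each orbit in $\mathcal E_+$ once, so these orbits are parametrized by
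$$(x,v)\in(-\infty,-\rho_1]\times S^{m-1}.$$

Since $U$ meets $\Lambda_+$, it contains a point $(p,0,0)\in M_+$ with $p\in R_+\setminus D$. It therefore contains $(p,0,v')$ for all small $v'$. An orbit whose parameter $x$ is very negative reaches $p$ with $v'$ very small. So there is $x_0<-\rho_1$ such that every orbit with parameter $x\le x_0$ meets $U$ at such a point.

The set $C=[x_0-1,-\rho_1]\times S^{m-1}\subset\Sigma$ is movable. Its points converge uniformly to $q_+$ in forward time, and have $|v|\to\infty$ uniformly in backward time.

Enlarge $K$ to contain the segments just described from $[x_0-1,x_0]\times S^{m-1}$ to $U$, and apply Lemma 4.1. Choose $g$ supported in $\Sigma_1\cap\{x\ge x_0-1\}$ such that
$$g\bigl([x_0-1,x_0]\times S^{m-1}\bigr)\supset C.$$
A long-time map of a suitable cutoff of $\partial_x$ does this.

By (a), $e(U)$ meets every orbit through $C$. By (b), it still meets the orbits with parameter $x<x_0-1$, and it still meets $\Lambda_\pm$.

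Finally, make the symmetric move for $\mathcal E_-$. By (b), this fixes the points of $\mathcal E_+$ and $\Lambda_\pm$. Now $U$ meets every orbit. ∎

## 6. Stability and smoothing

**Lemma 6.1.** *Let $Y$ be a $C^1$ field on an $n$-manifold, and let $K$ be a compact subset. Let $e$ be a $C^1$ embedding of a neighbourhood of $K$ into $N$, carrying $Y$ to a model field $X'$. Suppose $Y_j\to Y$ and $X_j\to X'$ in $C^1$.*

*Then, for large $j$, there are $C^1$ embeddings $e_j$ of a fixed neighbourhood of $K$, carrying $Y_j$ to $X_j$, with $e_j\to e$ in $C^1$. If $Y_j$ and $X_j$ are smooth, $e_j$ can be taken smooth.*

*Proof.* By Lemma 3.2, each point of $K$ lies on an embedded $Y$-segment in the domain of $e$ with both endpoints outside $K$. Thicken this segment to a flow box
$$P(\xi,t)=\varphi^Y_t(\iota(\xi)),\qquad \xi\in\mathbb R^{n-1},\ |\xi|\le1,\ t_0\le t\le t_1,$$
where $\iota$ is smooth and the end faces miss $K$. Choose finitely many such boxes whose parts $\{|\xi|<\frac12\}$ cover $K$. Fix a small compact neighbourhood $O$ of $K$ that misses all their end faces.

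For each box, choose smooth maps $\iota_j\to e\circ\iota$ in $C^1$, and put
$$P_j(\xi,t)=\varphi_t^{Y_j}(\iota(\xi)),\qquad Q_j(\xi,t)=\varphi_t^{X_j}(\iota_j(\xi)).$$
On a slightly larger box, these are embeddings for large $j$, and they converge in $C^1$ to $P$ and $e\circ P$. Let $\kappa(\xi)\in[0,1]$ be smooth, equal to $1$ for $|\xi|\le\frac12$ and to $0$ near $|\xi|=1$.

Start with arbitrary smooth maps $e_j\to e$ in $C^1$ on $O$. Treat the boxes one at a time. At points of $O$ in the current box, replace the coordinate expression $E_j=Q_j^{-1}e_jP_j$ by
$$(1-\kappa(\xi))\,E_j(\xi,t)+\kappa(\xi)\,(\xi,t).$$
Leave $e_j$ unchanged elsewhere. The end faces miss $O$ for large $j$, so the new map is $C^1$, and it is smooth if the data are smooth. It still converges to $e$, because $E_j\to\mathrm{id}$ in $C^1$.

In these coordinates, the equation $De_j\cdot Y_j=X_j\circ e_j$ reads $\partial_tE_j=(0,1)$. The replacement preserves this equation wherever it held, and establishes it where $\kappa=1$. After the last box, it holds on a fixed neighbourhood of $K$. For large $j$, the map $e_j$ is an embedding on a slightly smaller neighbourhood. ∎

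Call a field $Y$ *admissible on $K$* if some $C^1$ embedding of a neighbourhood of $K$ into $N$ carries $Y$ to a model field. By Lemma 6.1 with $X_j=X'$, admissibility on a compact set is a $C^1$-open condition.

**Lemma 6.2.** *Let $Y$ be a smooth field on $\mathbb R^n$, admissible on a closed ball $B$. Let $U\subset B$ be a nonempty open subset of $\mathbb R^n$. There is a smooth field $\widehat Y$ on $\mathbb R^n$ such that:*

* *$\widehat Y=Y$ on $B$;*
* *$\widehat Y$ is admissible on every compact set;*
* *every $\widehat Y$-orbit through $B$ meets $U$.*

*Proof.* By Proposition 5.1, there is an embedding $e$ near $B$ that carries $Y$ to a model field $X'$, with $e(U)$ meeting every orbit.

Cover $e(B)$ by the interiors of finitely many compact sets $O_i$ such that $\varphi^{X'}_{t_i}(O_i)\subset e(U)$ for suitable times $t_i$. By Lemma 3.1, all the connecting segments lie in a relatively compact open set $\Omega\subset N$ diffeomorphic to $\mathbb R^n$.

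Take smooth fields $X_j\to X'$ in $C^1$. Lemma 6.1 gives smooth embeddings $e_j\to e$ carrying $Y$ to $X_j$. For large $j$:

* $X_j$ is admissible on $\overline\Omega$;
* $e_j(B)\subset\Omega$;
* every point of $e_j(B)$ is joined to $e_j(U)$ by an $X_j$-segment in $\Omega$.

The last point uses that each compact subset of $e(U)$ lies in $e_j(U)$ for large $j$.

By the disc theorem [P], a smooth embedding of a closed $n$-ball into $\mathbb R^n$ extends to a diffeomorphism of $\mathbb R^n$. So $e_j|_B$ extends to a diffeomorphism $\Phi:\mathbb R^n\to\Omega$. Put $\widehat Y=\Phi^*X_j$. ∎

## 7. Proofs of the theorems

### The minimal flow

Let $U_1,U_2,\dots$ be a basis of nonempty bounded open subsets of $\mathbb R^n$. We construct increasing closed balls $B_i\supset U_i$, centred at $0$ and of radius $r_i\ge i$. We also construct real entire fields $Y_i$, admissible on $B_i$.

To start, take for $Y_1$ a constant field so large that $B_1$ is crossed in a very short time. A flow box of $X$ shows that it is admissible on $B_1$. Put $\epsilon_0=1$.

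Given $Y_i$, Lemma 6.2 provides a field $\widehat Y_i$, equal to $Y_i$ on $B_i$, with the property
$$(P_i)\qquad\text{every orbit through }B_i\text{ meets }U_i .$$
By compactness of $B_i$, we can choose $B_{i+1}$ and $0<\epsilon_i\le\epsilon_{i-1}/2$ so that every field within $\epsilon_i$ of $\widehat Y_i$ in $C^1(B_{i+1})$ satisfies $(P_i)$.

Let $\Delta$ be $\widehat Y_i-Y_i$ times a compactly supported cutoff equal to $1$ near $B_{i+1}$. Then $\Delta=0$ on $B_i$. As in Whitney's approximation theorem, put
$$\Delta_\delta(z)=(\pi\delta)^{-n/2}\int_{\mathbb R^n}\exp\Bigl(-\frac1\delta\sum_l(z_l-\xi_l)^2\Bigr)\Delta(\xi)\,d\xi,\qquad z\in\mathbb C^n.$$
This field is entire, and $\Delta_\delta\to\Delta$ in $C^1$ on $\mathbb R^n$ as $\delta\to0$.

If $|z|\le r_i/3$ and $|\xi|\ge r_i$, the real part of the sum is at least $r_i^2/3$. So $\Delta_\delta\to0$ uniformly on the complex ball $\{|z|\le r_i/3\}$. For small $\delta$, the field $Y_{i+1}=Y_i+\Delta_\delta$ is therefore admissible on $B_{i+1}$ and satisfies
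$$\|Y_{i+1}-\widehat Y_i\|_{C^1(B_{i+1})}<\epsilon_i/2,\qquad \sup_{z\in\mathbb C^n,\ |z|\le r_i/3}|Y_{i+1}-Y_i|<2^{-i}.$$

The fields $Y_i$ converge locally uniformly on $\mathbb C^n$ to an entire field $Y$. Since $\widehat Y_j=Y_j$ on $B_j$,
$$\|Y-\widehat Y_i\|_{C^1(B_{i+1})}<\sum_{j\ge i}\epsilon_j/2\le\epsilon_i .$$
So $Y$ satisfies every $(P_i)$. Each nonempty open set contains $U_i$ for infinitely many $i$. Hence every orbit of $Y$ is dense.

The field
$$V=\exp\Bigl(-\sum_l (Y^l)^2\Bigr)\,Y,$$
where $Y^l$ are the components of $Y$, is entire and has the same orbits. It is bounded on $\mathbb R^n$, hence complete. Theorem 1 now follows from the next lemma, which adapts a standard argument for compact spaces.

**Lemma 7.1.** *Let $\phi$ be a smooth minimal flow on a simply connected manifold $L$ of dimension at least $2$. Then $\phi_t$ is minimal for every $t\ne0$.*

*Proof.* We may assume $t>0$. Fix $z_0\in L$. If $S$ is nonempty and closed and $\phi_tS=S$, then $\phi_{[0,t]}S$ is closed and flow-invariant, so it equals $L$. Thus every such $S$ meets the compact set $\phi_{[-t,0]}(z_0)$. By Zorn's lemma there is a minimal such set $S$.

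Any two translates of $S$ under the flow are equal or disjoint. For $z\in S$, the set
$$\{\tau:\phi_\tau S=S\}=\{\tau:\phi_\tau z\in S\}$$
is therefore a closed subgroup of $\mathbb R$ containing $t$. If it is $\mathbb R$, then $S=L$ and we are done.

Otherwise it equals $d\mathbb Z$ with $d>0$. Assigning the value $\tau$ to $\phi_\tau S$ defines a map $L\to\mathbb R/d\mathbb Z$. This map is continuous, since $\phi_I S$ is closed for compact $I\subset\mathbb R$. It lifts to a continuous $\beta:L\to\mathbb R$ with $\beta(\phi_\tau z)=\beta(z)+\tau$. Then every orbit is a closed subset of measure zero, contradicting minimality. ∎

### Proof of Theorem 2

Let $\phi$ be the flow of $V$. Each $\alpha$- or $\omega$-limit set is empty or all of $\mathbb R^n$. The two limit sets of an orbit cannot both be empty, since the orbit would then be closed.

Hence, for any nonempty open sets $U,U'$, there are both positive and negative times $t$ with $\phi_tU\cap U'\ne\emptyset$. By Baire's theorem, some point $z_0$ has both half-orbits dense.

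The bounded analytic field
$$|z-z_0|^2e^{-|z-z_0|^2}\,V(z)$$
vanishes only at $z_0$. Its other orbits are the two open half-orbits of $z_0$ and the remaining orbits of $V$. All are dense. Since $n\ge3$, the space $\mathbb R^n\setminus\{z_0\}$ is simply connected. By Lemma 7.1, the time-one map is minimal on it. This proves the statement about $\mathbb R^n$.

For the sphere, multiply $V$ by a positive smooth function that decays, with all its derivatives, so fast that the product extends smoothly by zero to $S^n=\mathbb R^n\cup\{\infty\}$. The resulting flow fixes $\infty$ and is minimal on $\mathbb R^n$. Apply Lemma 7.1 again. ∎

## References

[A] S. Adams, *Real analytic counterexample to the freeness conjecture*, arXiv:1509.01607.

[AK] D. Anosov, A. Katok, *New examples in smooth ergodic theory. Ergodic diffeomorphisms*, Trans. Moscow Math. Soc. 23 (1970).

[B] A. Besicovitch, *A problem on topological transformation of the plane*, Fund. Math. 28 (1937).

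[BM] B. Brechner, R. D. Mauldin, *Homeomorphisms of the plane*, Pacific J. Math. 59 (1975).

[EPS] J. G. Espín Buendía, D. Peralta-Salas, G. Soler López, *Existence of minimal flows on nonorientable surfaces*, arXiv:1608.08788.

[FH] A. Fathi, M. Herman, *Existence de difféomorphismes minimaux*, Astérisque 49 (1977).

[G] W. Gottschalk, *Orbit-closure decompositions and almost periodic properties*, Bull. Amer. Math. Soc. 50 (1944).

[H] M. Handel, *There are no minimal homeomorphisms of the multipunctured plane*, Ergodic Theory Dynam. Systems 12 (1992).

[HLR] L. Hernández-Corbato, P. Le Calvez, F. R. Ruiz del Portal, *About the homological discrete Conley index of isolated invariant acyclic continua*, Geom. Topol. 17 (2013); arXiv:1302.1137.

[LY] P. Le Calvez, J.-C. Yoccoz, *Un théorème d'indice pour les homéomorphismes du plan au voisinage d'un point fixe*, Ann. of Math. 146 (1997).

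[M] R. D. Mauldin (ed.), *The Scottish Book*, 2nd ed., Birkhäuser, 2015.

[O] J. Oxtoby, *Note on transitive transformations*, Proc. Nat. Acad. Sci. USA 23 (1937).

[P] R. Palais, *Extending diffeomorphisms*, Proc. Amer. Math. Soc. 11 (1960).

[Sc] P. Schweitzer, *Counterexamples to the Seifert conjecture and opening closed leaves of foliations*, Ann. of Math. 100 (1974).

[Sm] S. Smale, *Differentiable dynamical systems*, Bull. Amer. Math. Soc. 73 (1967).
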